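\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}{Construction}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathbf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\title{\bf Edge flips renew the geometry of a random triangulation within $n^{3/2+\varepsilon}$ steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that $n^{3/2+\eps}$ random edge flips turn a uniform triangulation of the sphere with $n$ vertices into one whose scaling limit is an independent Brownian sphere. The main tool is an inequality for triangulated polygons, derived from the pentagon relation among flips: up to subpolynomial factors, rotating the boundary by $s$ edges costs only $s$ times the Dirichlet form. We combine it with the encoding of percolated triangulations by Kreweras walks.
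\end{abstract}

\section{Introduction}

Triangulations of the sphere were counted by Tutte in the 1960s, and since the 1980s they have served as a discrete model of two-dimensional gravity. Their geometry at equilibrium is now well understood. Consider rooted triangulations $T$ with $n$ vertices, loops and multiple edges allowed, and write $n^{-1/4}T$ for the vertex set with the graph distance multiplied by $n^{-1/4}$. Le Gall \cite{LG13} proved that for uniform $T$ this space converges, in the Gromov--Hausdorff topology, to a multiple $\mathbf S$ of the Brownian sphere.

Much less is known about their dynamics. To \emph{flip} an edge is to replace it by the other diagonal of the quadrilateral around it. (An edge with the same face on both sides is left alone, and a flipped root edge is oriented at random.) The chain $(T_n(k))_{k\ge0}$ that flips a uniform edge at each step is reversible for the uniform law, and flips have been used to sample random surfaces since the earliest simulations \cite{KKM85}. How many flips does it take to obtain a new surface?

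Budzinski \cite{Bud17} showed that the mixing time is at least of order $n^{5/4}$, even from a typical starting point. He conjectured that it is polynomial, and we know of no published polynomial upper bound for this chain. For quadrangulations, Caraceni and Stauffer \cite{CS20,Car20} bounded the relaxation time by $O(n^{11/2})$ using canonical paths, and their growth schemes \cite{CS21} were designed to carry that method to other classes of maps. For triangulations of a convex polygon, the best bound we know of is $n^2$ up to logarithms \cite{AFST26}.

We prove that the large-scale geometry is completely renewed much sooner than these upper bounds suggest.

\begin{theorem}\label{main}
Let $\eps>0$ and $k_n\ge n^{3/2+\eps}$, and let $T_n(0)$ be uniform. For every bounded continuous function $\psi$ on the Gromov--Hausdorff space,
\[\E\big[\psi(n^{-1/4}T_n(k_n))\,\big|\,T_n(0)\big]\longrightarrow\E[\psi(\mathbf S)]\quad\text{in probability.}\]
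In particular, $n^{-1/4}T_n(0)$ and $n^{-1/4}T_n(k_n)$ converge jointly to two independent copies of $\mathbf S$.
\end{theorem}

The exponent comes from the following inequality. Here $\P_\ell$ is the Boltzmann law on the set $\cT_\ell$ of triangulations of an $\ell$-gon, $\rho$ rotates the boundary by one edge, and
\[\cE(f)=\E_\ell\sum_e|f(T^e)-f(T)|^2,\]
where $T^e$ is obtained by flipping the inner edge $e$.

\begin{theorem}\label{rotation}
Let $\eps,D>0$. If $\ell$ is large enough, then for all $f:\cT_\ell\to\mathbb C$ with $|f|\le1$ and all $1\le s\le\ell$,
\[\E_\ell|f\circ\rho^s-f|^2\le\ell^\eps\,s\,\cE(f)+\ell^{-D}.\]
\end{theorem}

The obvious way to rotate by $s$ uses about $s\ell$ flips, and the resulting canonical paths give $s^2\ell$ in place of $s$. Macroscopic polygons in a triangulation of size $n$ typically have $\ell\approx\sqrt n$. Theorem~\ref{rotation} thus says that they turn freely after about $\sqrt n$ flips per edge.

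Theorem~\ref{main} concerns the scaling limit, from a typical start. It does not bound the spectral gap or the total variation mixing time, and we do not prove a matching lower bound. We do expect $3/2$ to be optimal. Heuristically, a flip at a triangle of Euclidean size $r$ in a conformal embedding changes conformal invariants by about $r^2$, and the KPZ relation predicts $\sum r^4\approx n^{-1/2}$.

The idea behind Theorem~\ref{rotation} comes from moduli spaces. There, twists are Hamiltonian flows \cite{Wol82}, and the symplectic structure has a combinatorial description on ribbon graphs \cite{Kon92}. Lemma~\ref{pentagon} is a discrete form of the corresponding integration by parts. We also borrow peeling along a random walk from Benjamini and Curien \cite{BC13}, and the device of moving the tip of a percolation exploration from Miller and Sheffield \cite{MS20}.

Sections~\ref{s:peel} and~\ref{s:walk} recall what we need about peeling and Kreweras walks. Section~\ref{s:res} gives a resistance estimate, which Section~\ref{s:rot} uses to prove Theorem~\ref{rotation}. In Section~\ref{s:swap} we turn rotations into operations on the limiting Brownian path. In Section~\ref{s:end} we show that these act ergodically and deduce Theorem~\ref{main}.

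\section{Triangulations of polygons and peeling}\label{s:peel}

\begin{definition}
The set $\cT_\ell$ consists of the triangulations of an $\ell$-gon with simple boundary, loops and multiple edges allowed, with boundary edges labelled counterclockwise by $\mathbb Z/\ell\mathbb Z$. The set $\cT_2$ includes the \emph{closed} 2-gon, whose sides are glued. If $T$ has $|T|$ inner vertices, then $\P_\ell(T)=(12\sqrt3)^{-|T|}/W_\ell$, where $W_\ell$ is the normalising constant.
\end{definition}

Krikun's formula \cite{Kri07} gives $W_\ell\sim c\,12^\ell\ell^{-5/2}$ and
\begin{equation}\label{volume}
\P_\ell(|T|=m)\le C\ell^{-2}(1+m/\ell^2)^{-5/2},
\end{equation}
with a matching lower bound for $m\ge\ell^2$. An event has \emph{overwhelming probability} if its complement has probability smaller than any negative power of the relevant large parameter.

To \emph{peel} an edge of an unexplored region, or \emph{hole}, is to reveal the triangle on it. This either discovers a new vertex or splits the hole in two. As long as edges are chosen without looking inside the holes, the holes are independent Boltzmann triangulations given what has been revealed \cite{CLG17}. If we follow one hole at each split, a sequence of steps leading from perimeter $\ell$ to perimeter $p$ has probability
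\begin{equation}\label{htransform}
\frac{12^{-p}W_p}{12^{-\ell}W_\ell}\prod q(\text{step})\asymp(\ell/p)^{5/2}\prod q(\text{step}).
\end{equation}
Under the probability law $q$, a vertex is discovered with probability $1/\sqrt3$. With probability $12^{-k}W_{k+1}$, the step \emph{swallows} $k\ge0$ edges on a given side and cuts off a Boltzmann hole of perimeter $k+1$. The change in perimeter is centred and is attracted to the spectrally negative $3/2$-stable law.

The dual graph $T^*$ has a vertex for each triangle and a leaf for each boundary edge. The edge at leaf $p$ is the \emph{leg} $p$. Two consecutive legs form an \emph{ear} if they share a vertex. The \emph{contour} is the walk around the outer face of $T^*$. Its length between consecutive leaves is the degree of a boundary vertex, and these degrees have exponential tails uniformly in $\ell$ \cite[Proposition 30]{CLG19}.

\section{Loopless triangulations and Kreweras walks}\label{s:walk}

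The \emph{core} of $T\in\cT_\ell$ is obtained by deleting all loops with their interiors and collapsing the resulting faces of degree two. Under $\P_\ell$ it is a loopless Boltzmann triangulation, with weight $2/27$ per inner vertex and partition function $W^\circ_\ell\sim c\,9^\ell\ell^{-5/2}$. One recovers $T$ by replacing the edges of the core with i.i.d.\ pieces of finite mean size (see \cite[Section 7]{AHS20}). Formula \eqref{htransform} holds for the core with $9$ and $W^\circ$ in place of $12$ and $W$. A vertex is now discovered with probability $2/3$, and $k\ge1$.

We colour the inner vertices of the core black or white uniformly at random.

\begin{construction}[Bernardi; Bernardi, Holden, Sun \cite{Ber07,BHS23}]\label{word}
The \emph{exploration} of a coloured loopless triangulation $H$ starts by peeling its root edge. If a white vertex is discovered, the remaining hole is rooted at the right new edge; for a black vertex, at the left one. At a split, each hole is rooted at its new edge. One continues in every hole.

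Now fix a second boundary edge, the \emph{target}. We say that $H$ has \emph{type} $(i,j)$ if root and target are separated by $i$ edges on the left and $j$ on the right. Define a word $w(H)$ as follows.
\begin{itemize}
\item If $H$ is the closed 2-gon, then $w(H)$ is empty.
\item If the first step discovers a vertex and leaves the hole $H'$, then $w(H)$ is $a\,w(H')$ for a white vertex and $b\,w(H')$ for a black one.
\item Otherwise let $H'$ be the hole containing the target. The other hole $H''$ takes as its target its non-root edge at the apex of the peeled triangle. Then $w(H)$ is $a\,w(H'')\,c\,w(H')$ if $H''$ is on the right, and $b\,w(H'')\,c\,w(H')$ if it is on the left.
\end{itemize}
With $a=(1,0)$, $b=(0,1)$ and $c=(-1,-1)$, the word is a walk in the quadrant from $(i,j)$ to $(0,0)$. For type $(\ell-2,0)$ this is a bijection onto all such walks, and a walk of length $m$ has probability proportional to $3^{-m}$.
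\end{construction}

The factors $a\,w(H'')\,c$ and $b\,w(H'')\,c$ are \emph{cone words}. They can be recognised by reading backwards from their last letter. Hence every prefix factors uniquely into letters $a,b$ and cone words, which we call \emph{maximal} in that prefix.

Consider a branch of the exploration ending in some \emph{final hole}. Each step has a side: a white vertex counts as left, a black vertex as right, and a split has the side of the hole it cuts off. Let $X^L$ and $X^R$ be the partial sums of the perimeter changes on the two sides. A hole that is cut off is \emph{pending} if it contains the current target. The whole word consists of three parts:
\begin{itemize}
\item one factor per step, namely a maximal cone word for each non-pending hole and a single letter for every other step;
\item the word of the final hole;
\item the words of the pending holes in reverse order, each preceded by $c$.
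\end{itemize}
When the word of the current hole begins, the walk is at
\begin{equation}\label{position}
\text{type of the current hole}+\sum_{\text{pending holes}}\big(\text{type}+(1,1)\big).
\end{equation}
A step that leads to perimeter $p$ changes the second coordinate of the current type by the rule
\begin{equation}\label{reflect}
j\mapsto\max\big(0,\min(p-2,\,j+\Delta X^R)\big).
\end{equation}
Thus $j-X^R$ evolves by successive projections onto the intervals $[-X^R,p-2-X^R]$. In particular, the type is a Lipschitz function of $(X^L,X^R)$ for the uniform norm.

A \emph{cone excursion} of a continuous path $Z$ is its restriction to an interval $[s,u]$ on which $Z\in Z_u+\mathbb R_+^2$, where $s<u$ is minimal. It is \emph{maximal before $t$} if it ends before $t$ and lies in no other cone excursion ending before $t$. Let $Z^\ell$ be the walk of the core with type $(\ell-2,0)$, with space divided by $\ell$ and time by $\ell^2$. We use the following known results.

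\begin{proposition}\label{known}
\begin{itemize}
\item[(i)] The walk $Z^\ell$ and the core converge jointly in law to a pair $(Z,\mathbf D)$ \cite[Theorem 1.2]{GHS21}. Here the core carries its boundary curve, its distances divided by $\sqrt\ell$, and its counting measure divided by $\ell^2$. Up to constant factors, $\mathbf D$ is the free Brownian disk of perimeter $1$. It is a function of $Z$, and its area is proportional to the duration $\zeta$ of $Z$ \cite{DMS21,MS19,MS20}.
\item[(ii)] Given $\zeta$, the law of $Z$ is the only law on paths from $(1,0)$ to $(0,0)$ through the open quadrant with the following property. On each compact subinterval of $(0,\zeta)$, given the rest of the path, it is a bridge of the limiting Brownian motion of correlation $1/2$, conditioned to stay in the quadrant \cite[Theorem 3.1]{MS19}.
\item[(iii)] For the unconditioned Brownian motion, the cone excursions that are maximal before $t$ cover almost all earlier times. Read backwards, they form a Poisson point process \cite[Section 10.2]{DMS21}, \cite[Proposition 3.2]{DPW25}.
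\item[(iv)] Fix $t,u>0$. Jointly with (i), the maximal cone words of length at least $u\ell^2$ in the prefix of length $t\ell^2$ converge to the cone excursions of duration at least $u$ that are maximal before $t$. This is part of the convergence of branches of the exploration in \cite{BHS23}.
\end{itemize}
\end{proposition}

Away from its two ends, $Z^\ell$ is a bridge conditioned on an event of non-vanishing probability. By the local limit theorem, events there that are unlikely for the unconditioned walk are also unlikely for $Z^\ell$.

\section{Bounding resistances}\label{s:res}

Let $\cR(u,v)$ be the effective resistance in $T$, with unit conductances. The \emph{energy} of a function on a graph is the sum of its squared increments over the edges.

\begin{proposition}\label{resistance}
For every $\eps>0$, with overwhelming $\P_\ell$-probability, $\cR(u,v)\le\ell^\eps$ for all boundary vertices $u,v$.
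\end{proposition}

Gwynne and Miller \cite{GM21} proved polylogarithmic resistance bounds in the infinite triangulation. We need a boundary estimate with a much smaller failure probability, and we give a direct proof.

Let $\N$ be the sum, over all leaves, of the law of simple random walk on $T^*$ started at that leaf and stopped at the next leaf it reaches. This measure is invariant under time reversal, and it gives mass one to the traversals of each oriented edge. The harmonic extension of a function $\phi$ on the leaves has energy $\frac12\N|\phi(\text{start})-\phi(\text{end})|^2$. If $u$ and $v$ bound the boundary arc $I$, planar duality gives
\begin{equation}\label{dual}
\cR(u,v)=\N(\text{start}\in I,\ \text{end}\notin I).
\end{equation}
The walk \emph{surrounds} a vertex $x$ of $T$ if some closed piece of it has non-zero winding number around $x$. For a function $V$ on the vertices of $T$, let $\operatorname{osc}V$ be its oscillation over the vertices of the visited triangles.

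\begin{lemma}\label{osc}
There is a universal $C$ such that $\N[(\operatorname{osc}V)^2]$ is at most $C$ times the energy of $V$, and $\N(\text{the walk surrounds }x)\le C$ for every inner vertex $x$.
\end{lemma}

\begin{proof}
We use the decomposition of Lyons and Zheng \cite{LZ88}. Let $\theta$ be antisymmetric on the oriented edges of $T^*$, and let $S_k$ be its sum along the first $k$ steps of the walk $Y$. Let $b(y)$ be the mean of $\theta$ over the edges leaving $y$, with $b=0$ at the leaves. Then $M_k=S_k-\sum_{i<k}b(Y_i)$ is a martingale after the first step, so $\N[\max M_k^2]\le C\|\theta\|_2^2$. The same holds for the analogue $M^*$ built from the reversed walk. For a walk of length $m$,
\[2S_k=M_k-(M^*_m-M^*_{m-k})-b(Y_k).\]
Hence $\N[\max S_k^2]\le C\|\theta\|_2^2$. For the first claim, apply this to the increments of the average of $V$ over a triangle, with $\theta=0$ on the legs. The squared oscillation within a visited triangle is bounded by its sum over all visited triangles.

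For the second claim, let $V$ be the potential of the unit current from $x$ to the grounded boundary. The function $\min(V,1)$ has energy at most $1$. So the walks that visit a triangle with a vertex in $\{V\ge1\}$ have bounded mass. Let $\theta$ be the current through the edges having an endpoint in $\{V<1\}$, transferred to their duals. These edges only cross levels below $2$, and each level carries total current $1$, so $\|\theta\|_2^2\le2$. For any remaining walk, the sum of $\theta$ along a closed piece is its winding number around $x$. The bound on $S$ concludes the proof.
\end{proof}

\begin{lemma}\label{first}
Uniformly over boundary vertices, $\E_\ell\cR(u,v)\le\ell^{o(1)}$.
\end{lemma}

\begin{proof}
Start the walk at leaf $0$. Whenever it is about to enter the unexplored hole, peel the edge it crosses. At a split, reveal the whole hole of smaller perimeter. Call the boundary edges of $T$ \emph{old} and all other edges \emph{new}. After $j$ peeling steps, let $N_j$ count the new edges on the boundary of the hole, and let $O_j$ count the old edges no longer on it. Stop when the walk ends or when $\max(N_j,O_j)\ge r$. Let $A_r$ be the latter event, and let $\tau_r$ be the number of steps performed.

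Let $\P_\infty$ be the half-plane law, under which the steps are i.i.d.\ with law $q$. By \eqref{htransform}, for $\ell\ge10r$ the law of the stopped exploration under $\P_\ell$ is at most $C\P_\infty$, and the two laws are comparable before the last step. A walk that ends at distance $r$ from its start realises $A_r$. By \eqref{dual} it is therefore enough to prove
\[a(r):=\P_\infty(A_r)\le r^{-1+o(1)}.\]

Suppose a step swallows $k\ge2$ edges. With probability bounded below, the two edges of the swallowed hole at the apex lie in one triangle, and the next two moves take the walk through this triangle and across the last swallowed edge. For $k=1$ the hole is closed with positive probability, and one move does the same.

If that edge is old, the walk ends. Hence the number of times $O$ increases has a geometric tail.

If that edge is new and $k\ge2$, the walk is back in a triangle it has visited. The resulting closed piece crosses the former hole exactly once, and separates the inner vertices of the swallowed hole from the old edges. These vertices, of order $k^2$ on average, are thus surrounded. Summing over $k\le(N_j-1)/2$, step $j+1$ surrounds on average at least $c\sqrt{N_j}$ further vertices when $N_j\ge5$.

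On the other hand, rotation invariance, Lemma~\ref{osc} and \eqref{volume} bound the mean number of surrounded vertices under $\P_\ell$ by $C\E_\ell|T|/\ell\le C\ell$. Taking $\ell=10r$, we get
\[\E_\infty\sum_{j<\tau_r}\sqrt{N_j}\,\mathbf 1_{N_j\ge5}\le Cr.\]

Now $X=N-O$ is a random walk, and $N_j\ge X_j-\min_{i\le j}X_i$. Split the first $k$ steps into windows of length $k^{1-\alpha}$, with $\alpha$ small. Independently and with probability bounded below, $X$ spends the second half of a window at least $k^{2(1-\alpha)/3}$ above its value at the start of that window. With overwhelming probability this happens in a positive fraction of the windows. Since $\alpha$ is arbitrary, Markov's inequality gives
\begin{equation}\label{tau}
\P_\infty(\tau_r\ge k)\le r\,k^{-4/3+o(1)}.
\end{equation}

Let $\beta=\liminf(-\log a(r)/\log r)\ge0$, and suppose that $\beta<1$. With $r'=k^{2/3}$ we have, for every $r$,
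\[\P_\infty(\tau_r\ge k)\le\P_\infty(\tau_{r'}\ge k)+a(r')\le k^{-2\beta/3+o(1)}.\]
Take $k=r^{3/2-\alpha}$. With overwhelming probability, $X$ stays below $r/2$ for $k$ steps and $O$ increases at most $\log^2r$ times. In that case $A_r$ can occur within $k$ steps only if some step swallows at least $r/\log^3r$ edges. Therefore
\[a(r)\le\P_\infty(\tau_r\ge k)+r^{-3/2+o(1)}\,\E_\infty\min(\tau_r,k)\le r^{-1+4\alpha/3+o(1)}+r^{-\beta-\alpha/3+o(1)}.\]
For small $\alpha$ this contradicts the definition of $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{resistance}]
Write $\cR=\cR(u,v)$. We show by induction on $k$ that $\E_\ell\cR^k\le\ell^{o(1)}$. Markov's inequality and a union bound then give the result.

Let $V$ be the potential of the unit current from $u$ to $v$, whose energy is $\cR$. By Lemma~\ref{osc}, $\N(\operatorname{osc}V\ge\cR/2)\le4C/\cR$. So once $\cR$ exceeds a constant, at least half of the mass in \eqref{dual} has $\operatorname{osc}V<\cR/2$.

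Reveal only the triangles that the walk visits, and let $A$ be the set of their vertices. If $u\notin A$, let $\cR_u$ be the resistance, within the hole containing $u$, from $u$ to a boundary vertex of that hole in $A$. Otherwise let $\cR_u=0$. Define $\cR_v$ likewise. The function $(V-\max_AV)^+$ vanishes on $A$ and has energy at most its value at $u$. By Dirichlet's principle, $V(u)-\max_AV\le\cR_u$. The same argument applies at $v$, so $\operatorname{osc}V<\cR/2$ implies $\cR\le2\cR_u+2\cR_v$. Thus
\[\cR^{k+1}\le C_k+2\,\N\big[(2\cR_u+2\cR_v)^k;\ \text{start}\in I,\ \text{end}\notin I\big].\]
Given the exploration, the holes are Boltzmann, and their perimeters are at most $6(\ell+|T|)$. By the induction hypothesis, for every $\alpha>0$,
\[\E_\ell\cR^{k+1}\le C_k+C_{k,\alpha}\,\E_\ell\big[\cR\,(\ell+|T|)^\alpha\big].\]
On $\{|T|\le\ell^4\}$ we apply Lemma~\ref{first}. The complement contributes $O(1)$ by \eqref{volume}, since $\cR\le\ell$.
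\end{proof}

\section{Rotating triangulated polygons}\label{s:rot}

Let $\Delta_p$ be the triangle on the boundary edge $p$. Let $s_pT$ be obtained by flipping the side of $\Delta_p$ that follows $p$ counterclockwise, with $s_pT=T$ if that side is on the boundary. In $T^*$, this slides leg $p$ forward along the contour past one vertex.

For a function $G(T,\Delta)$ of a triangulation and one of its triangles, set
\[\mathcal D(G)=\E_\ell\sum_e\max|G(T,\Delta)-G(T',\Delta')|^2.\]
The maximum is over $T'\in\{T,T^e\}$ and over the triangles $\Delta$ of $T$ and $\Delta'$ of $T'$ that are adjacent to $e$.

\begin{lemma}\label{pentagon}
For all bounded $f$ and $G$,
\[\Big|\E_\ell\sum_pG(T,\Delta_p)\big(f(s_pT)-f(T)\big)\Big|\le C\sqrt{\cE(f)\,\mathcal D(G)}.\]
\end{lemma}

\begin{proof}
A \emph{flag} is a pair $(T,x)$, where $x$ is a side of a triangle $\Delta$ and the next side $e$ counterclockwise separates two distinct triangles. Give it the value $G(T,\Delta)(f(T^e)-f(T))$. We must bound the sum of these values over the flags with $x$ on the boundary.

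Flipping $e$ and replacing $x$ by the next side of the quadrilateral permutes the flags in cycles of length at most four. Along a cycle, $\P_\ell$ is constant and the increments of $f$ sum to zero. So we may subtract a constant from $G$ on each cycle. By Cauchy--Schwarz, the sum over \emph{all} flags obeys the stated bound.

Next consider the flags for which a third triangle lies across $x$. The three triangles form a pentagon with vertices in $\mathbb Z/5\mathbb Z$, triangulated by $x=(i+3,i)$ and $e=(i,i+2)$. Flipping $e$ replaces this fan at $i$ by the fan at $i+3$, which again carries exactly one such flag. These flags therefore fall into cycles of length at most five, along which the increments of $f$ sum to zero. Their sum obeys the same bound.

In any other flag with $x$ not on the boundary, $x$ is glued to another side of the quadrilateral. If that side is adjacent to $x$, the flags of the two glued sides have opposite increments of $f$, and the same argument applies. If it is opposite, the quadrilateral is an annulus and the flip is a Dehn twist, so $T^e=T$. The lemma follows by subtraction.
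\end{proof}

The bound involves only increments of $G$. We shall build $G$ out of $f$ itself.

\begin{construction}[moving an ear]
Let $T/p$ be obtained by deleting leg $p$ and smoothing its vertex. For $1\le j\le\ell-2$, define $M_{p,j}T\in\cT_\ell$ as follows. Start from $T/p$, lower the labels $p+1,\dots,p+j-1$ by one, and replace leg $p+j$ by an ear with labels $p+j-1,p+j$. To define $M_{p,0}T$, replace leg $p-1$ of $T/p$ by an ear with labels $p-1,p$.

Let $\mathcal X$ be the set of pairs $(T,p)$ such that legs $p-1$ and $p$ form an ear, with weights $\P_\ell(T)$. The map $U(T,p)=(M_{p,1}T,p+1)$ is a weight-preserving bijection of $\mathcal X$, and
\[U^j(T,p)=(M_{p,j}T,p+j),\qquad U^{\ell-1}(T,p)=(\rho T,p-1),\]
where $\rho$ lowers every label by one.
\end{construction}

Let $|f|\le1$ and put $F(T,p)=f(T)$. Norms and inner products below are those of $L^2(\mathcal X)$. Set
\[\Gamma=\max_{1\le r\le\ell/2}\frac1r\|F\circ U^r-F\|^2.\]
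We write $A\preceq B$ if, for all $\eps,D>0$, we have $A\le\ell^\eps B+\ell^{-D}$ for large $\ell$, uniformly in $f$ and in the integer parameters.

\begin{lemma}\label{ear}
We have $\Gamma\preceq\cE(f)$, and $|\langle F\circ U-F,F\circ U^j\rangle|\preceq\cE(f)$ for $1\le j\le\ell/2$.
\end{lemma}

\begin{proof}
Call $T$ \emph{typical} if its boundary degrees and boundary resistances are at most $d=\ell^\eps$. This has overwhelming probability. All quantities below are $O(\ell+|T|)$, so by \eqref{volume} the other triangulations contribute negligibly.

The triangulations with a given $T/p$ form a path of slides from $M_{p,0}T$ to $M_{p,1}T$. If one of them is typical, there are at most $2d$ of them. So each $M_{p,j}$ preserves weights and is at most $2d$-to-one on typical triangulations. For $r\le\ell/2$ and $i+r\le\ell-2$, it follows that
\begin{equation}\label{basic}
\E_\ell\sum_p|f(T)-f(M_{p,0}T)|^2\preceq\cE(f),\qquad
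\E_\ell\sum_p|f(M_{p,i+r}T)-f(M_{p,i}T)|^2\preceq r\Gamma.
\end{equation}
Put $\phi_T(p)=\overline{f(M_{p,j}T)}$, which depends only on $T/p$. Telescoping along the paths of slides,
\[\langle F\circ U-F,F\circ U^j\rangle=\E_\ell\sum_p\phi_T(p)\big(f(s_pT)-f(T)\big).\]
Let $G(T,\cdot)$ be the harmonic extension of $\phi_T$ to $T^*$, and let $\mathcal H$ be its mean energy. We claim that
\begin{equation}\label{claim}
\mathcal H+\mathcal D(G)\preceq\cE(f)+\Gamma.
\end{equation}
Replacing $\phi_T(p)$ by $G(T,\Delta_p)$ costs at most $C\sqrt{\cE(f)\mathcal H}$. So Lemma~\ref{pentagon} and \eqref{claim} give
\[|\langle F\circ U-F,F\circ U^j\rangle|\preceq\sqrt{\cE(f)(\cE(f)+\Gamma)}.\]
Since $\|F\circ U^r-F\|^2=2\operatorname{Re}\sum_{j=1}^r\langle F\circ U-F,F\circ U^j\rangle$, the same bound holds for $\Gamma$, and the lemma follows. It remains to prove \eqref{claim}.

\smallskip\emph{The energy.} For $1\le r\le\ell/4$, let $S=M_{p+r,j}T$ and $S'=M_{p,j+r}T$. Both have an ear on leg $p+r+j$ of $T$, and they differ in which leg was deleted. Hence
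\[M_{p,r-1}S=M_{p+r-1,0}S'.\]
We pass from $S$ to $M_{p,0}S$, then to $M_{p,r-1}S$, then to $S'$, and finally to $M_{p,j}T$. Each of the four changes is controlled by \eqref{basic} and the bound on multiplicities. This gives
\begin{equation}\label{holder}
\E_\ell\sum_p|\phi_T(p+r)-\phi_T(p)|^2\preceq r\big(\cE(f)+\Gamma\big),
\end{equation}
which extends to all $r\le\ell$ by the triangle inequality.

Average $\phi_T$ over successive dyadic partitions of the boundary. This writes it as a constant plus $O(\log\ell)$ functions of the form $\sum_Ic_I\mathbf 1_I$. Here the arcs $I$ are disjoint, and if their parent arcs have length at most $r$, then
\[\sum_I|c_I|^2\le Cr^{-2}\sum_{|p-p'|\le r}|\phi_T(p)-\phi_T(p')|^2.\]
By \eqref{dual}, for typical $T$ the harmonic extension of such a function has energy at most $2d\sum|c_I|^2$. With \eqref{holder}, we obtain $\mathcal H\preceq\cE(f)+\Gamma$.

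\smallskip\emph{Changing the graph.} A flip of $e$ changes both the graph and the boundary values. First keep the boundary values fixed. Let $g$ be their harmonic extension before the flip, and let $m$ be its largest increment on the five dual edges at the endpoints of $e$. In the new graph, define $\tilde g$ by giving both new vertices the value of $g$ at one of the old ones. The old current extends to a divergence-free flow in the new graph, and this flow differs from the gradient of $\tilde g$ by $O(m)$ on five edges. A unit dipole across an edge has potential at most $1$ everywhere. So $\tilde g$ is within $O(m)$ of the new harmonic extension. The total contribution to $\mathcal D(G)$ is $O(\mathcal H)$, as is that of the terms with $T'=T$.

\smallskip\emph{Changing the boundary values.} Let $\omega_T(\Delta,p)$ be harmonic measure in $T^*$. By Jensen's inequality, what remains is at most a constant times
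\[\E_\ell\sum_e\sum_{\Delta\text{ adjacent to }e}\sum_p\omega_T(\Delta,p)\,|f(M_{p,j}T)-f(M_{p,j}T^e)|^2.\]
If $e$ is a side of $\Delta_p$, the two triangulations are equal. Otherwise they are $S=M_{p,j}T$ and $S^e$. So it suffices to fix $S$ and $\Delta$, and to show that $\omega_T(\Delta,p)$ sums to $O(d^2\log\ell)$ over the pairs $(T,p)$ with $T$ typical and $M_{p,j}T=S$.

Such a pair is determined by the position on the contour of $S^*$ where leg $p$ is attached. To exit through that leg, the walk must first hit an inner endpoint of the edge carrying it. Until then it moves as in $S^*$ and is stopped no later. So the sum is at most $C\sum_yg(y)$. Here $y$ runs along the contour of $S^*$, and $g$ is the potential of the unit current from $\Delta$ to the leaves.

The function $\min(g,t)$ has energy at most $t$, and every contour point is within $3d$ steps of a leaf along the contour. Hence $\sum_y\min(g(y),t)^2\le Cd^2t$, and so $\#\{y:g(y)\ge t\}\le Cd^2/t$. The contour has length $O(\ell d)$ and $g\le3d$ on it. Integrating over $t$ gives the required bound.
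\end{proof}

\begin{proof}[Proof of Theorem~\ref{rotation}]
Suppose first that $f\circ\rho=e^{i\omega}f$ with $|\omega|\le\pi$. Decompose $F=\sum F_\kappa$ into eigenfunctions of $U$, with eigenvalues $e^{i\kappa}$ and $\kappa\in(-\pi,\pi]$. Then $(\ell-1)\kappa\equiv\omega$ modulo $2\pi$. So apart from $\kappa_0=\omega/(\ell-1)$, all frequencies satisfy $|\kappa|\ge\pi/(\ell-1)$. For these we have $|\kappa|\le C\sum_{r\le\ell/2}r^{-2}|e^{ir\kappa}-1|^2$, and therefore
\[\sum_{\kappa\ne\kappa_0}|\kappa|\,\|F_\kappa\|^2\le C\Gamma\log\ell\preceq\cE(f).\]
Taking imaginary parts in Lemma~\ref{ear} with $j=1$ gives $\big|\sum_\kappa\sin\kappa\,\|F_\kappa\|^2\big|\preceq\cE(f)$. Together, these show that $|\kappa_0|\,\|F\|^2\preceq\cE(f)$. By \eqref{basic} and the bound on multiplicities, $\ell\,\E_\ell|f|^2\preceq\|F\|^2+\cE(f)$. We conclude that
\[|\omega|\,\E_\ell|f|^2\preceq\cE(f).\]
A general $f$ is a sum of $\ell$ eigenfunctions of $\rho$, each bounded by $1$. They are orthogonal in $L^2$, and also for $\cE$ because $\rho$ commutes with flips. Since $|e^{is\omega}-1|^2\le2s|\omega|$, the theorem follows.
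\end{proof}

\section{Rearranging explorations}\label{s:swap}

Let $f_\ell:\cT_\ell\to[-1,1]$ satisfy
\begin{equation}\label{slow}
\cE(f_\ell)\le\ell^{-1-\eps}
\end{equation}
along some sequence of $\ell$. Pass to a subsequence along which $(f_\ell,Z^\ell)$ converges in law to $(f,Z)$, and put $\bar f(Z)=\E[f\mid Z]$. The aim of this section is the following invariance.

\begin{proposition}\label{swap}
Fix $t>0$. Almost surely on $\{t<\zeta\}$, exchanging two cone excursions that are maximal before $t$ does not change $\bar f$, provided that the new path stays in the quadrant. Such exchanges preserve null sets.
\end{proposition}

Let $\tilde f$ be the conditional expectation of $f_\ell$ given the core. We only use Theorem~\ref{rotation} through the next lemma.

\begin{lemma}\label{twist}
Let a possibly randomised peeling of the core select at most one hole, of perimeter in $[c\ell,C\ell]$. Rotating the content of this hole by a uniform amount changes $\tilde f$ by $o(1)$ in $L^2$.
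\end{lemma}

\begin{proof}
Assign to the hole the pieces that replace its boundary edges. Given everything outside, it is then a Boltzmann triangulation. Apply Theorem~\ref{rotation} to it and average over the outside. The Dirichlet forms inside the hole average to at most $\cE(f_\ell)$. We conclude by \eqref{slow} and Jensen's inequality.
\end{proof}

\begin{definition}
Fix $K$. A \emph{history} consists of $m+1$ steps, where $m\le K\ell^{3/2}$, and a final hole whose perimeter is $\ell$ plus the sum of the perimeter changes. All holes come with their coloured contents. We require the last step to be a split whose two holes have perimeters in $[\ell/K,K\ell]$. The history is \emph{valid} if the perimeter never drops below $2$. Its \emph{class} consists of the histories obtained by permuting its first $m$ steps and changing their sides.
\end{definition}

A valid history is a coloured core with a marked branch, and its probability is given by the loopless version of \eqref{htransform}. The same formula defines a measure $\mu$ on all histories, which is uniform on each class. It is at most $C(K)$ times the law in which $m$ is uniform, the first $m$ steps are i.i.d., and the last step swallows a uniform number of edges in $[1,K\ell]$. Under that law, $(X^L,X^R)$ rescales to a pair of independent stable processes.

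Let $\eta<1/K$ and $\delta>0$. A step is \emph{large} if it cuts off a hole of perimeter at least $\eta\ell$. Cut the history into \emph{blocks}: a block ends after $\lfloor\delta\ell^{3/2}\rfloor$ steps or at a large step, whichever comes first. A block that ends at a large step is a \emph{fork}. The \emph{orbit} of a history is obtained by moving its forks among the other blocks and changing the sides of an even number of large steps, leaving the last block untouched.

The \emph{width} of a block is the sum of the ranges of $X^L$ and $X^R$ over its steps that are not large. Given $\kappa\ge100\eta$ and $K'$, a history is \emph{good} if
\begin{itemize}
\item its perimeter stays in $[\kappa\ell,K'\ell]$, and its large steps swallow at most $K'\ell$ edges in total;
\item its forks have width at most $\eta\ell/10$, and its other blocks have width at most $5\eta\ell$.
\end{itemize}
By the stable limit, valid histories that are not good have small $\mu$-measure if we choose $\kappa$, $\eta$, $1/K'$ and $\delta$ small, in this order.

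\begin{lemma}\label{blocks}
There is a function $f^*$ with $|f^*|\le1$, constant on orbits, such that $\mu(|\tilde f-f^*|\mathbf 1_{\rm good})\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
An orbit that contains a good history has bounded size. It suffices to show that $\tilde f$ is asymptotically equal, in $L^1(\mu)$, on any two good members of an orbit. We can then let $f^*$ be its average over the good members.

Regard a fork, without the content of its large hole, as having two \emph{outputs}, left and right. Any other block has one output. An \emph{assembly} is a plane tree of blocks with coloured triangulations at its leaves. Its root and each of its outputs is a hole, and carries an \emph{offset}: the number of edges by which the root edge of the hole is moved before the exploration resumes. A history is an assembly with zero offsets.

We shall meet only boundedly many tree shapes. In all our assemblies the current perimeter stays in $[\eta\ell,C\ell]$, so a fork ends exactly when both new holes have perimeter at least $\eta\ell$. The assembly can therefore be read from its shape, its offsets and the coloured triangulation by a peeling exploration. Changing one offset rotates one hole. By Lemma~\ref{twist}, replacing zero offsets by uniform ones, one at a time, changes $\tilde f$ by $o(1)$.

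Suppose a block $B'$ is attached to an output of a block $B$, and let $H$ be the hole at one output of $B'$. Together with whatever hangs from its other output, each block is a triangulated disk. It is glued to the hole below it along an arc whose length is at most its width plus one. Assume that the perimeter of $H$ is at least twice the sum of these two lengths. Then for a positive proportion of offsets, the disk of $B$ is glued directly to $H$, away from the disk of $B'$. The same triangulation is then described by the assembly in which $B$ and $B'$ are \emph{transposed}, each keeping what hangs from its other output. This correspondence of offsets is injective, and it changes their probabilities by a bounded factor. Hence a transposition changes $\tilde f$ by $o(1)$, also for zero offsets.

Starting from a good history, use transpositions to move all forks to the end, just before the last block. This only increases the perimeters between blocks, so every transposition is allowed. The forks can then be permuted freely. Finally, let $C,C'$ be consecutive forks, and let $x,y,z$ be the three holes below them. The six transpositions
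\begin{gather*}
C(C'(x,y),z)\to C'(C(x,z),y)\to C(x,C'(z,y))\to C'(z,C(x,y))\\
\to C(C'(z,x),y)\to C'(C(z,y),x)\to C(z,C'(y,x))
\end{gather*}
exchange the two outputs of both forks. They are allowed because $x,y,z$ have perimeters at least $\eta\ell$, while forks have width at most $\eta\ell/10$. These operations generate all even changes of sides.
\end{proof}

Next we show that the walk hardly depends on the order of the small steps. Given $\eta'$ and $J$, the \emph{sketch} of a history records its class, together with the order, sides and times of the steps that cut off holes of perimeter at least $\eta'\ell$. Times are rounded to multiples of $\ell^{3/2}/J$.

\begin{lemma}\label{sketch}
Sample $h$ from $\mu$, normalised, and sample $h'$ from $\mu$ conditioned to have the same sketch. Let $\ell\to\infty$, then $J\to\infty$, then $\eta'\to0$. With probability tending to one, either both histories are invalid, or both are valid and the following holds. Their rescaled walks are uniformly within $o(1)$, and the two holes of the last step occupy the same rescaled time intervals up to $o(1)$.
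\end{lemma}

\begin{proof}
All assertions below hold with probability tending to one. By Doob's inequality, the partial sums of the unrecorded steps are within $O(\eta'^{1/4}\ell)$ of their means. So the paths $(X^L,X^R)$ of $h$ and $h'$ are within $o(\ell)$, after a small time change that matches the recorded steps. The minimum of the limiting perimeter has no atom. Hence either both histories are invalid, or both have perimeters of order $\ell$ throughout. Assume the latter. By \eqref{reflect}, their current types are also within $o(\ell)$.

Fix a small $\gamma$, and call a hole \emph{big} if its perimeter is at least $\gamma\ell$. The size of a step that cuts off a big hole has a spread-out law, independent of the past. So the step does not land near the target, and the hole is pending in $h$ if and only if it is pending in $h'$. Just before such a step, $X^L$ and $X^R$ exceed their minima over a short preceding window by order $\ell$. By \eqref{reflect}, both coordinates of the current type are then of order $\ell$.

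A big hole that does not contain the current target has the same word in $h$ and $h'$. One that does, including possibly the final hole, receives two targets. They are at distance $o(\ell)$ from each other, at distance of order $\ell$ from its root, and independent of its content. Its two words agree until the branch towards one target separates it from the other. The stable process does not creep downwards, so this happens only once the perimeter is $o(\ell)$. By \eqref{volume}, only $o(\ell^2)$ letters then remain.

The holes that are not big contain $O(\sqrt\gamma\,\ell^2)$ letters on average. We also need the pending ones among them to have small total perimeter. The word of the final hole contains one of a bounded number of fixed times. After such a time, cut the walk whenever both coordinates reach a new minimum together. The pending holes are among the resulting pieces. For the unconditioned walk these pieces are i.i.d., and by Construction~\ref{word} a piece encodes a hole of perimeter $p$ with probability
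\[\tfrac13(p-1)\,9^{2-p}\,W^\circ_p\asymp p^{-3/2}.\]
So the perimeters below $\gamma\ell$ that occur before the first one above $C\ell$ have mean sum $O(\sqrt{C\gamma}\,\ell)$. This smallness transfers to $Z^\ell$ away from its end, and near its end the remaining displacement is small.

By \eqref{position}, the words of the big holes therefore start at nearly the same times and positions in the two walks, and they cover nearly all times. Since the walks are tight, we conclude by letting $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{swap}]
Fix $u>0$, and list the maximal cone words of length at least $u\ell^2$ in the prefix of length $t\ell^2$. Call the last one the \emph{guard}. Let $\sigma$ exchange two others, at fixed places in the list. Let $A$ be the event that they exist and that the new walk stays in the quadrant. Then $\sigma$ is a probability-preserving involution of $A$. We shall prove that, for bounded Lipschitz $\Psi$,
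\begin{equation}\label{goal}
\E\big[\tilde f\,\mathbf 1_A\big(\Psi(Z^\ell)-\Psi(\sigma Z^\ell)\big)\big]\to0.
\end{equation}
In the limit, the exchanged path almost surely either leaves the quadrant or stays in its interior. So Proposition~\ref{known}(iv) shows that $\sigma$ preserves the law of $Z$ on $A$, and \eqref{goal} gives $\bar f=\bar f\circ\sigma$ there. Maximal cone excursions accumulate at $t$, so any two of them are covered by some rational $u$.

Mark the branch that ends with the step cutting off the guard. For large $K$ it is a history with high probability. Indeed, the two last perimeters are of order $\ell$ by Proposition~\ref{known}. The bound on $m$ follows from \eqref{htransform}: a $q$-walk is unlikely to stay positive for much longer than $\ell^{3/2}$ steps, and from any start it spends on average $O(\ell^{3/2})$ steps at heights $O(\ell)$ before it becomes negative.

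For such a history, let $\Upsilon$ be the factor multiplying $\tilde f$ in \eqref{goal}. Set $\Upsilon=0$ on all other histories. We must show that $\mu(\tilde f\Upsilon)\to0$.

The map $\sigma$ permutes two factors of the prefix before the guard, and does not touch the rest of the word. By Section~\ref{s:walk}, it preserves the number of steps, the last step, the final hole and the collection of holes cut off. So it preserves classes, and \emph{$\Upsilon$ has mean zero on every class}.

Let $\Upsilon^\circ$ be the conditional expectation of $\Upsilon$ given the sketch. By Lemma~\ref{sketch} and Proposition~\ref{known}(iv), two histories with the same sketch have close walks and close long maximal cone words. In particular, the last step cuts off the guard in both or in neither. So we can fix $\eta'$ and $J$ to make $\mu|\Upsilon-\Upsilon^\circ|$ as small as we like.

Now choose $\kappa$, then $\eta$ much smaller than $\eta'$ and $\kappa$, then $K'$, and then $\delta$. Outside a set of small measure, $m$ is much larger than $\delta\ell^{3/2}$ times the number of forks, and some large step is not recorded in the sketch. That step absorbs the parity constraint. In a uniform member of the orbit, the recorded steps other than the last therefore have uniform order, uniform sides and nearly uniform times. The same is true in a uniform member of the class. Hence the mean of $\Upsilon^\circ$ over the orbit is close to its mean over the class, which is zero. By Lemma~\ref{blocks}, each of
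\[\mu\big((\tilde f-f^*)\Upsilon\big),\qquad\mu\big(f^*(\Upsilon-\Upsilon^\circ)\big),\qquad\mu\big(f^*\Upsilon^\circ\big)\]
can thus be made arbitrarily small for large $\ell$. Their sum is $\mu(\tilde f\Upsilon)$.
\end{proof}

\section{Renewing the disk and the sphere}\label{s:end}

\begin{proposition}\label{disk}
Under \eqref{slow}, $\bar f$ is a function of $\zeta$. Consequently, $\E[f\mid\mathbf D]$ is a function of the area of $\mathbf D$.
\end{proposition}

\begin{proof}
Write $Z=(L,R)$. Fix rationals $0<t_1<t_2$ and work on $\{t_2<\zeta\}$. Call a cone excursion \emph{free} if it is maximal before some time later than its end.

\smallskip\emph{Exchanging small excursions.} Suppose $\min(L,R)\ge\delta$ on $[t_1,t_2]$. We claim that exchanging two disjoint free excursions $e,e'$ in this interval preserves $\bar f$, provided their diameters are below a threshold that depends only on $\delta$ and $Z|_{[0,t_1]}$.

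The excursions that are maximal before $t_1$ accumulate at time $0$, where $R=0$. Pick one of them, $e_0$, of diameter at most $\delta/4$ and on which $R\le\delta/4$. Perform the exchanges
\[(e_0,e,e')\to(e,e_0,e')\to(e',e_0,e)\to(e_0,e',e).\]
If $e$ and $e'$ are small enough, all these paths stay in the quadrant. A cone excursion is maximal before $t$ exactly when the two coordinates, started at its end, do not reach a running minimum together before $t$. For the first position this holds up to the former time $t_1$ by the choice of $e_0$. It continues to hold up to $t_2$, because $R$ then stays above $\delta/2$. So Proposition~\ref{swap}, at rational times just after the second or third position, applies to each exchange.

\smallskip\emph{Shifting the path.} The operation below changes nothing outside $[t_1,t_2]$. By absolute continuity, we may compute as if the increments on this interval were those of an unconditioned Brownian motion, with $\bar f=0$ on paths that leave the quadrant.

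Let $u$ be small. Read the path backwards from $t_2$ and cut it into i.i.d.\ \emph{rounds}. A round lasts until the first maximal excursion of duration above $u$, seen from the start of the round, either is complete or has lasted $2u$. In the first case we \emph{select} that excursion. By Proposition~\ref{known}(iii), the selected excursions are free, i.i.d., and independent of everything else. By scaling, rounds have durations of order $u$ with exponential tails. A selected excursion has a displacement of order $\sqrt u$, with non-degenerate law, along one of the axes.

Let $I,I'$ be consecutive intervals of equal length, compactly contained in $(t_1,t_2)$. By the law of large numbers, they correspond up to $o(1)$ to two deterministic ranges of order $1/u$ selected excursions. Pair these up in order. Independently for each pair, with probability $\lambda\sqrt u$, do the following: if both displacements are horizontal, put the longer one first. Call the new path $Z^{(u)}$.

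The law of each pair acquires a density between $1-\lambda\sqrt u$ and $1+\lambda\sqrt u$. So the density of $Z^{(u)}$ is bounded in $L^2$ as $u\to0$. The total duration moved tends to zero. By the law of large numbers, $Z^{(u)}\to Z+g$ uniformly in probability, where $g$ is a horizontal tent function on $I\cup I'$ with height proportional to $\lambda$. If we treat the pairs one at a time, all intermediate paths lie between $Z$ and $Z+g$, up to $o(1)$.

So when $Z$ and $Z+g$ both stay in the open quadrant, the first part gives $\bar f(Z^{(u)})=\bar f(Z)$ with probability tending to one. By Lusin's theorem and the bound on densities, $\bar f(Z^{(u)})\to\bar f(Z+g)$ in probability. Hence $\bar f(Z+g)=\bar f(Z)$ almost surely on that event. The same holds for vertical tents.

\smallskip\emph{Conclusion.} Condition on $Z$ outside a compact rational subinterval of $(0,\zeta)$, and expand the bridge inside in the Schauder basis of tent functions. Its coefficients are independent Gaussian vectors, conditioned on the path lying in a convex open set. We have shown that $\bar f$ is almost everywhere constant on each finite-dimensional section of this set. So it agrees there with a tail function of the coefficients, and it is constant by Kolmogorov's zero-one law.

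Thus, given $\zeta$, the law of $Z$ weighted by $2+\bar f$ has the resampling property in Proposition~\ref{known}(ii). By uniqueness, the weight is constant. The last assertion follows from Proposition~\ref{known}(i).
\end{proof}

We need three known facts to pass to the sphere.
\begin{itemize}
\item Uniform triangulations also converge as measured metric spaces \cite{LG13,Bud18}, and the limiting measure has full support. So for each $r>0$, with probability close to one, every ball of radius $rn^{1/4}$ contains at least $cn$ vertices, if $c$ is small enough.
\item Let $\mathbf D_a$ be the Brownian disk of perimeter $1$ and area $a$. As $a\to\infty$, the space $a^{-1/4}\mathbf D_a$ converges to the Brownian sphere and its boundary shrinks to a point \cite{Bet15,BMR19}.
\item Peel the uniform infinite triangulation, filling in the finite holes. After $k$ steps the perimeter and volume are of orders $k^{2/3}$ and $k^{4/3}$, and the rescaled perimeter converges to a stable process conditioned to stay positive. Given the perimeter process, the filled holes are independent Boltzmann triangulations \cite{CLG17}.
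\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to treat bounded Lipschitz $\psi$. Put $\psi_n(T)=\psi(n^{-1/4}T)$, and define $\cE$ on the sphere by the same formula as before, using the uniform law. We first show that
\begin{equation}\label{cov}
|f_n|\le C\ \text{ and }\ \cE(f_n)\le Cn^{-1/2-\eps}\quad\text{imply}\quad\operatorname{Cov}(f_n,\psi_n)\to0.
\end{equation}

Open the root edge and insert a loop, so that $T$ becomes a triangulation of a 1-gon. Peel it by any fixed rule, filling in the hole with fewer vertices at each split. Stop when the perimeter first equals $\ell=\lfloor\delta\sqrt n\rfloor$. Let $X$ be the explored part, $V$ its number of vertices, and $H$ the remaining hole. Given $X$, the hole is uniform with $n-V$ inner vertices.

Let $A$ be the event that $V\le\ell^2/\eta$ and that some hole of perimeter at least $\eta\ell$ has been filled. In the infinite triangulation, $A$ has probability close to one if $\eta$ is small. Applying \eqref{volume} to the first such hole gives
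\[\P(A,\,V=v)\le C(\eta)\,\ell^{-2}.\]
Take $\delta$ small given $\eta$. By Krikun's formula, the ratio between the laws of $X$ in the finite and infinite triangulations is then close to one on $A$. So both statements hold for $T$ as well.

Define a function on $\cT_\ell$ by
\[F(H_0)=\E[f_n\mathbf 1_A\mathbf 1_{H=H_0}]\big/\P_\ell(H_0).\]
It is a combination of the values $f_n(X\cup H_0)$, with non-negative coefficients that depend only on $X$ and $|H_0|$. Their sum is $\P(A,V=n-|H_0|)/\P_\ell(|T|=|H_0|)$, which is at most $C(\eta,\delta)$ by the lower bound in \eqref{volume}. Flips in $H_0$ preserve $|H_0|$ and are flips of the sphere. Hence $F$ is bounded and $\cE(F)\le C(\eta,\delta)\cE(f_n)$, so Proposition~\ref{disk} applies to a multiple of $F$ along any convergent subsequence.

On $A$, the core of $H$ has asymptotically a fixed proportion of the $n-V$ vertices, and $V/n\le\delta^2/\eta$. So the area of the limiting disk is $(c+o(1))\delta^{-2}$ as $\delta\to0$. By Proposition~\ref{disk} and the convergence of $a^{-1/4}\mathbf D_a$, there is a constant $m$, independent of $(f_n)$, such that
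\begin{equation}\label{core}
\lim_{\delta\to0}\limsup_{n\to\infty}\Big|\E\big[f_n\mathbf 1_A\big(\psi(n^{-1/4}\operatorname{core}H)-m\big)\big]\Big|=0.
\end{equation}

Distances between core vertices, measured in the core or in $T$, differ by at most the diameter of the boundary in the core. This is a vanishing multiple of $n^{1/4}$ as $\delta\to0$. Every other vertex lies in $X$ or inside a loop of $H$. Each such region has a vanishing proportion of the vertices and is bounded by core vertices. By the lower bound on volumes of balls, every vertex is therefore close to the core. So we may replace the core by $T$ in \eqref{core}. Letting $\eta\to0$ gives $\E[f_n(\psi_n-m)]\to0$. The case $f_n=1$ gives $\E\psi_n\to m$, and \eqref{cov} follows.

Let $P$ be the transition operator of the chain, and let $\nu_n$ be the spectral measure of $\psi_n-\E\psi_n$. Put $t=n^{3/2+\eps}$ and $f_n=e^{t(P-I)}\psi_n$. Then $f_n$ is bounded, and
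\[\cE(f_n)=2(3n-6)\langle f_n,(I-P)f_n\rangle\le Cn/t.\]
So \eqref{cov} gives $\int e^{-t(1-\lambda)}\,d\nu_n(\lambda)\to0$. A single flip changes each distance by at most one, so also $\int(1-\lambda)\,d\nu_n(\lambda)\to0$. Therefore
\[\operatorname{Var}(P^{k_n}\psi_n)=\int\lambda^{2k_n}\,d\nu_n\le\int e^{-t(1-\lambda)}\,d\nu_n+\nu_n([-1,0])\longrightarrow0.\]
Since $\E\psi_n\to\E\psi(\mathbf S)$, this proves the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHS20} M. Albenque, N. Holden and X. Sun, \emph{Scaling limit of triangulations of polygons}, Electron. J. Probab. 25 (2020).
\bibitem{AFST26} V. L. Alev, D. Frishberg, M. Sarantis and P. Tetali, \emph{Faster mixing for triangulations via transport flows}, arXiv:2605.02067.
\bibitem{BMR19} E. Baur, G. Miermont and G. Ray, \emph{Classification of scaling limits of uniform quadrangulations with a boundary}, Ann. Probab. 47 (2019).
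\bibitem{BC13} I. Benjamini and N. Curien, \emph{Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points}, Geom. Funct. Anal. 23 (2013).
\bibitem{Ber07} O. Bernardi, \emph{Bijective counting of Kreweras walks and loopless triangulations}, J. Combin. Theory Ser. A 114 (2007).
\bibitem{BHS23} O. Bernardi, N. Holden and X. Sun, \emph{Percolation on triangulations: a bijective path to Liouville quantum gravity}, Mem. Amer. Math. Soc. 289 (2023), no. 1440.
\bibitem{Bet15} J. Bettinelli, \emph{Scaling limit of random planar quadrangulations with a boundary}, Ann. Inst. H. Poincar\'e Probab. Stat. 51 (2015).
\bibitem{Bud17} T. Budzinski, \emph{On the mixing time of the flip walk on triangulations of the sphere}, C. R. Math. 355 (2017).
\bibitem{Bud18} T. Budzinski, \emph{The hyperbolic Brownian plane}, Probab. Theory Related Fields 171 (2018).
\bibitem{Car20} A. Caraceni, \emph{A polynomial upper bound for the mixing time of edge rotations on planar maps}, Electron. J. Probab. 25 (2020).
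\bibitem{CS20} A. Caraceni and A. Stauffer, \emph{Polynomial mixing time of edge flips on quadrangulations}, Probab. Theory Related Fields 176 (2020).
\bibitem{CS21} A. Caraceni and A. Stauffer, \emph{Growing uniform planar maps face by face}, arXiv:2110.14575.
\bibitem{CLG17} N. Curien and J.-F. Le Gall, \emph{Scaling limits for the peeling process on random maps}, Ann. Inst. H. Poincar\'e Probab. Stat. 53 (2017).
\bibitem{CLG19} N. Curien and J.-F. Le Gall, \emph{First-passage percolation and local modifications of distances in random triangulations}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019); arXiv:1511.04264.
\bibitem{DPW25} W. Da Silva, E. Powell and A. Watson, \emph{Growth-fragmentations, Brownian cone excursions and SLE(6) explorations of a quantum disc}, arXiv:2501.03010.
\bibitem{DMS21} B. Duplantier, J. Miller and S. Sheffield, \emph{Liouville quantum gravity as a mating of trees}, Ast\'erisque 427 (2021).
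\bibitem{GHS21} E. Gwynne, N. Holden and X. Sun, \emph{Joint scaling limit of site percolation on random triangulations in the metric and peanosphere sense}, Electron. J. Probab. 26 (2021).
\bibitem{GM21} E. Gwynne and J. Miller, \emph{Random walk on random planar maps: spectral dimension, resistance and displacement}, Ann. Probab. 49 (2021).
\bibitem{KKM85} V. Kazakov, I. Kostov and A. Migdal, \emph{Critical properties of randomly triangulated planar random surfaces}, Phys. Lett. B 157 (1985).
\bibitem{Kon92} M. Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).
\bibitem{Kri07} M. Krikun, \emph{Explicit enumeration of triangulations with multiple boundaries}, Electron. J. Combin. 14 (2007).
\bibitem{LG13} J.-F. Le Gall, \emph{Uniqueness and universality of the Brownian map}, Ann. Probab. 41 (2013).
\bibitem{LZ88} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
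\bibitem{MS19} J. Miller and S. Sheffield, \emph{Liouville quantum gravity spheres as matings of finite-diameter trees}, Ann. Inst. H. Poincar\'e Probab. Stat. 55 (2019).
\bibitem{MS20} J. Miller and S. Sheffield, \emph{Liouville quantum gravity and the Brownian map}, I, Invent. Math. 219 (2020); II, Ann. Probab. 49 (2021).
\bibitem{Wol82} S. Wolpert, \emph{The Fenchel--Nielsen deformation}, Ann. of Math. 115 (1982).
\end{thebibliography}
\end{document}
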